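\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hM}{\widehat{M}}
\newcommand{\Proof}{\noindent{\bf Proof.} }
\newcommand{\QED}{\hfill$\blacksquare$\bigskip}

\title{\Large\bf An optimal search problem for Gaussian random fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the problem of finding the maximum of a Gaussian field on $[0,1]^d$ from exact evaluations at sequentially chosen points. We regard a search as a fragmentation of the cube which is halted along a stopping line, and compare its many blocks with the one that contains the maximiser. For a Mat\'ern field of any smoothness $\nu>0$, we show that the least expected error after $n$ evaluations is $\exp\{-\Theta(n^{2\nu/(2\nu+d)})\}$, and that the least expected cumulative regret is $\Theta((\log n)^{d/(2\nu)})$. If the number of evaluations may be random, the mean number needed for expected error $\eps$ has order $(\log 1/\eps)^{1+d/(2\nu)}$ when $\nu<2$, and $(\log 1/\eps)^{d/(2\nu)}$ when $\nu>2$. The Brownian case answers a question of Grill, Valko and Munos.
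\end{abstract}

\section{Mat\'ern random fields}

Gaussian fields have served as models for an unknown objective function since Kushner \cite{Ku} proposed searching for the highest point of a curve as though it were a Brownian path. The idea now underlies Bayesian optimisation, where Mat\'ern fields are a standard choice of model. A basic question is how quickly the best sequential method finds the maximum when the model is correct. To our knowledge this has remained open even for Brownian motion. The purpose of this paper is to determine the optimal rate in every dimension and for every degree of smoothness. Our terminology follows the work of Kyprianou and Pardo \cite{KP}, who posed an optimal stopping problem for a fragmentation process in terms of stopping lines and reduced it to a problem for one tagged fragment. Here the search itself fragments the domain, and the tag is carried by the maximiser.

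The problem is stated in Section \ref{S:problem}, where earlier work is also reviewed, and its solution is Theorem \ref{main}. We begin with the properties of the field that will be needed.

Let $\D=[0,1]^d$, fix $\nu>0$ and put $s=\nu+d/2$. Write $H^s(\D)$ for the restrictions to $\D$ of functions in the Sobolev space $H^s(\R^d)$, with the quotient norm. Let $X=\{X(t):t\in\D\}$ be a centred Gaussian field with continuous paths, and let $(\mathcal H,\|\cdot\|)$ be its Cameron--Martin space. We make one assumption.

\medskip
{\bf (A1):} $\mathcal H=H^s(\D)$, with equivalent norms.
\medskip

\noindent This holds for every stationary field whose spectral density lies between two positive multiples of $(1+|\omega|^2)^{-s}$, and so for the Mat\'ern field of smoothness $\nu$ (cf.\ \cite{VZ}). It also holds, with $d=1$ and $\nu=1/2$, for Brownian motion started from an independent standard normal variable. The letters $c,C$ denote positive constants which depend only on the law of $X$ and may change from line to line. We write $a\asymp b$ for $cb\le a\le Cb$.

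We shall use the following classical facts (cf.\ \cite{Bo}). If $\mu$ is a finite linear combination of point evaluations, then
\begin{equation}\label{var}
{\rm Var}\,\mu(X)=\sup\{\mu(h)^2:\|h\|\le1\}.
\end{equation}
If $S$ is a continuous seminorm on $C(\D)$ and $S(h)\le\sigma\|h\|$ on $\mathcal H$, then Borell's inequality states that
\begin{equation}\label{borell}
\P\big(S(X)>\E S(X)+x\big)\le e^{-x^2/(2\sigma^2)},\qquad x>0.
\end{equation}
For $h\in\mathcal H$ there is a centred normal variable $Z(h)$, with variance $\|h\|^2$, such that for every measurable set of paths $E$,
\begin{equation}\label{CM}
\P(X-h\in E)=\E\big[e^{-Z(h)-\|h\|^2/2}\,\mathbf 1_{\{X\in E\}}\big].
\end{equation}
Every uniform neighbourhood of an element of $\mathcal H$ has positive probability. Finally, by (\ref{var}) and the Sobolev embedding, the variance of $X(t)-X(t')$ is at most $C|t-t'|^{\min(\nu,1)}$. Kolmogorov's criterion therefore gives $\gamma\in(0,\nu)$ and a variable $\Gamma$ with $\E\Gamma^2<\infty$ such that
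\begin{equation}\label{holder}
|X(t)-X(t')|\le\Gamma|t-t'|_\infty^\gamma,\qquad t,t'\in\D.
\end{equation}

Let $\Q_k$ be the set of closed cubes $2^{-k}(a+\D)\subset\D$ with $a\in\mathbb Z^d$. We call them the {\it blocks} of generation $k$, and write $k(Q)=k$ for $Q\in\Q_k$. The blocks of all generations form a $2^d$-ary tree with root $\D$. By a {\it subtree} we mean a set of blocks which contains the parent of each of its members other than $\D$. Put $M=\max_\D X$, let $\vartheta$ be a maximiser, and let $B_0\supset B_1\supset\cdots$ be blocks $B_k\in\Q_k$ containing $\vartheta$. Ties are broken lexicographically. This sequence is our {\it tagged fragment}.

Fix a finite set of {\it nodes} in $\D$ at which interpolation by polynomials of total degree at most $\lfloor\nu\rfloor$ is uniquely solvable. Translating and scaling gives nodes in any cube $Q\subset\D$. Let $I_Qh$ be the polynomial which interpolates $h$ at these nodes. There is a constant $\Lambda$, independent of $Q$, such that $\sup_Q|I_Qh|$ is at most $\Lambda$ times the largest value of $|h|$ at the nodes. If $Q$ has side $\rho$, set
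\[
S_Q(h)=\rho^{-\nu}\sup_Q|h-I_Qh|.
\]
The estimates in the next two lemmas are of a standard kind. For part (iii) of the first, see also \cite{VZ}.

\begin{lemma}\label{approx}
\begin{itemize}
\item[(i)] If $Q_k\subset\D$ are cubes, one for each $k$ in a set of non-negative integers, and $Q_k$ has side in $[2^{-k},2^{2-k}]$, then $\sum_kS_{Q_k}(h)^2\le C\|h\|^2$ for all $h\in\mathcal H$.
\item[(ii)] $\E S_Q(X)\le C$ for every cube $Q\subset\D$.
\item[(iii)] $\P(\sup_\D|X|\le C2^{-k\nu})\ge\exp(-C2^{kd})$ for all $k\ge0$.
\end{itemize}
\end{lemma}

\Proof Extend $h$ to $\R^d$ so that $\|h\|_{H^s}\le C\|h\|$. Let $\Delta_jh$ be the part of $h$ with frequencies $2^{j-1}<|\omega|\le2^j$, or $|\omega|\le 1$ when $j=0$. Put $a_j=\|\Delta_jh\|_{H^s}$ and $m=\lfloor\nu\rfloor+1$. By Fourier inversion and Cauchy--Schwarz, the derivatives of $\Delta_jh$ of order $i\le m$ are bounded by $C2^{j(i-\nu)}a_j$. Since $I_Q$ fixes polynomials of degree less than $m$, Taylor's formula gives
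\[
S_{Q_k}(h)\le C\sum_{j\ge0}\min\{2^{(k-j)\nu},2^{(j-k)(m-\nu)}\}\,a_j .
\]
Young's convolution inequality now proves (i).

Let $Q$ have side $\rho$. Divide it dyadically $j\ge1$ times, and let $Q'$ be one of the resulting cubes, with parent $Q''$. On $Q'$ we have $I_{Q'}X-I_{Q''}X=I_{Q'}(X-I_{Q''}X)$. Let $\zeta_j$ be the largest value of $|X-I_{Q''}X|$ at a node of $Q'$, over all such $Q'$. Telescoping and using the continuity of $X$,
\[
\sup_Q|X-I_QX|\le\Lambda\sum_{j\ge1}\zeta_j .
\]
By (i) and (\ref{var}), $\zeta_j$ is the largest modulus among at most $C2^{jd}$ centred normal variables with standard deviation at most $C\rho^\nu2^{-j\nu}$. Hence $\E\zeta_j\le C\rho^\nu2^{-j\nu}\sqrt{j+1}$, and (ii) follows.

For (iii), take $Q=\D$ and let $\zeta_0$ be the largest value of $|X|$ at its nodes. If $\zeta_j\le2^{-k\nu-|j-k|\nu/2}$ for all $j\geq0$, then $\sup|X|\le C2^{-k\nu}$. \v Sid\'ak's inequality \cite{Si} states that, for jointly normal centred variables $Y_i$, the probability that $|Y_i|\le x_i$ for all $i$ is at least $\prod_i\P(|Y_i|\le x_i)$. So the event above has probability at least
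\[
\exp\Big\{-C\sum_{j\le k}2^{jd}(k-j+1)-C\sum_{j>k}2^{jd}\exp(-c2^{(j-k)\nu})\Big\}\ge\exp(-C2^{kd}).
\]
\QED

For $\varphi\in C_c^\infty(\R^d)$ and a block $Q=2^{-k}(a+\D)$, write $\varphi_Q(t)=2^{-k\nu}\varphi(2^kt-a)$.

\begin{lemma}\label{split}
Let $\varphi\in C_c^\infty(\R^d)$.
\begin{itemize}
\item[(i)] There is a constant $C_\varphi$ such that $\|\sum_Qa_Q\varphi_Q\|\le C_\varphi(\sum_Qa_Q^2)^{1/2}$ for every finitely supported family $(a_Q)$.
\item[(ii)] For small enough $\kappa>0$, the field $X$ has the law of $F+\kappa\sum_Qg_Q\varphi_Q$, where the $g_Q$ are independent standard normal variables and $F$ is an independent continuous field. It also has the law of $t\mapsto F'(t)+\kappa\langle g,t\rangle$, where $g$ is standard normal in $\R^d$ and $F'$ is an independent continuous field.
\end{itemize}
\end{lemma}

\Proof Put $f_k=\sum_{Q\in\Q_k}a_Q\varphi_Q$ and $\alpha_k^2=\sum_{Q\in\Q_k}a_Q^2$, and fix an integer $m>s$. In what follows the constants may depend on $\varphi$. Within a generation the supports have bounded overlap, so $\|f_k\|_{L^2}\le C2^{-ks}\alpha_k$ and $\|f_k\|_{H^m}\le C2^{k(m-s)}\alpha_k$. Therefore
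\[
\|\Delta_jf_k\|_{H^s}\le C\min\{2^{(j-k)s},2^{(k-j)(m-s)}\}\,\alpha_k ,
\]
and Young's inequality gives (i).

If $\kappa C_\varphi\le1$, then (i) and (\ref{var}) show that $\kappa^2\sum_Q\mu(\varphi_Q)^2\le{\rm Var}\,\mu(X)$ for all $\mu$. Thus the covariance of $X$ minus that of $\kappa\sum_Qg_Q\varphi_Q$ is positive semidefinite. Let $F$ be an independent centred Gaussian field with this covariance. Its increments have no larger variance than those of $X$, so it has a continuous version. The series converges uniformly, since $\max_{Q\in\Q_k}|g_Q|=O(\sqrt{k+1})$ almost surely. The second representation follows in the same way, because the coordinate functions belong to $\mathcal H$.
\QED

\section{Stopping lines}

A stopping line halts each branch of a fragmentation at its own time. The notion is due, in this setting, to Bertoin \cite{Be}, and stopping lines are the strategies of the optimal stopping problem in \cite{KP}. Every sequential search determines an object of the same kind.

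\begin{definition}\rm
Let $U$ be a uniform variable independent of $X$. A {\it search} consists of points $t_1,\dots,t_N\in\D$ and an estimate $\hM$, where $1\le N<\infty$ almost surely. After $i$ evaluations, the decision whether to stop, and then either $\hM$ or the next point $t_{i+1}$, are given measurable functions of $U,X(t_1),\dots,X(t_i)$.

A block is {\it explored} if its interior contains one of $t_1,\dots,t_N$. The explored blocks form a subtree. The maximal unexplored blocks form the {\it stopping line} of the search.
\end{definition}

The blocks here are dependent, and the decision to explore one may use values observed in the others. What survives of the usual branching property at a stopping line is the following. {\it If $Q$ is unexplored, then changing $X$ in the interior of $Q$ changes none of $N$, $t_1,\dots,t_N$ and $\hM$.} This is immediate by induction on the number of evaluations.

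In \cite{KP}, exchangeability turns a sum over the blocks of a stopping line into an expectation for the tagged fragment. We obtain an inequality of similar form by using (\ref{CM}) to move the tag into a prescribed block. Hiding a bump between the evaluation points is a familiar device for lower bounds (cf.\ \cite{Bu}).

Fix $\chi\in C_c^\infty((0,1)^d)$ with $0\le\chi\le1$ and with value $1$ at the centre of $\D$. For $y>0$, call a block {\it $y$-neglected} if it is unexplored and $X\ge M-y$ at its centre.

\begin{lemma}[Many-to-one inequality]\label{M21}
Let $k\ge0$ and $y>0$. Put $b=2C_\chi y2^{k\nu}$ and, for $Q\in\Q_k$, put $h_Q=2y2^{k\nu}\chi_Q$. Let $E_Q$ be the event that $Q$ is $y$-neglected and $|M-\hM|<y/2$. For every search,
\begin{equation}\label{m21}
\E\Big[\sum_{Q\in\Q_k}e^{-Z(h_Q)-b^2/2}\,\mathbf 1_{E_Q}\Big]\le\P\big(B_k\text{ is unexplored},\ M-\hM>y/2\big).
\end{equation}
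Consequently, for every $u>0$,
\begin{equation}\label{neglect}
\begin{split}
&\P(\text{some block of }\Q_k\text{ is $y$-neglected})\\
&\qquad\qquad\le2^{kd}e^{-u^2/2}+2e^{ub+b^2/2}\,\P(|M-\hM|\ge y/2).
\end{split}
\end{equation}
\end{lemma}

\Proof We have $\|h_Q\|\le b$ by Lemma \ref{split}. Apply (\ref{CM}) conditionally on $U$. It shows that the term of index $Q$ on the left of (\ref{m21}) is at most the probability that $E_Q$ occurs for the path $X'=X-h_Q$.

Suppose that it does, and let $M'=\max X'$. The paths $X$ and $X'$ differ only in the interior of $Q$, so the search treats them identically. At the centre of $Q$ we have $X\ge M'-y+2y$, while $X\le M'$ outside the interior of $Q$. Hence $B_k=Q$, this block is unexplored, and $M-\hM\ge M'+y-\hM>y/2$. The events $\{B_k=Q\}$ are disjoint, and summing over $Q$ gives (\ref{m21}).

If some block is $y$-neglected, then either $|M-\hM|\ge y/2$, or $Z(h_Q)>ub$ for some $Q\in\Q_k$, or the sum in (\ref{m21}) is at least $e^{-ub-b^2/2}$. A normal tail bound and Markov's inequality give (\ref{neglect}).
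\QED

\section{An optimal search problem}\label{S:problem}

We want to find the rates of the three quantities
\begin{align}
\mathsf e(n)&=\inf\{\E|M-\hM|:N\le n\},\label{e}\\
\mathsf n(\eps)&=\inf\{\E N:\E|M-\hM|\le\eps\},\label{n}\\
\mathsf r(n)&=\inf\Big\{\E\sum_{i=1}^n(M-X(t_i)):N=n\Big\},\label{r}
\end{align}
where the infima are over all searches, together with searches which attain these rates.

One may think of a prospector who learns the grade of an ore body by drilling holes. In (\ref{e}) the number of holes is fixed in advance. In (\ref{n}) drilling may continue for as long as the findings warrant, and only the mean cost matters. In (\ref{r}), the cumulative regret, each hole is also worked for profit and sites may be used repeatedly. The estimate $\hM$ is arbitrary, but our upper bounds will be attained with $\hM=X(\hat t)$ for an evaluated point $\hat t$. The results therefore apply equally to the problem of exhibiting a point where $X$ is nearly maximal.

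The many-to-one inequality replaces the constraint on the error by a constraint on the position of the stopping line. The next lemma says that, wherever $X$ is within $y$ of its maximum, an accurate search must explore down to blocks of side about $(y/\sqrt{\log1/\eps})^{1/\nu}$.

\begin{lemma}\label{line}
Fix $A\ge2$ and put $\eta=1/(8\max(d,\nu))$. For real $K$, let $\ell$ be the largest integer with $10C_\chi A2^{\ell\nu}\le\sqrt K$. If $K$ is large enough, then for every search with $\E|M-\hM|\le e^{-K}$ the following holds with probability at least $1-e^{-K/5}$:
\begin{equation}\label{star}
\text{for every integer }0\le j\le\eta K,\text{ no block of }\Q_{\ell+j}\text{ is $A2^{-j\nu}$-neglected.}
\end{equation}
\end{lemma}

\Proof Apply (\ref{neglect}) with $k=\ell+j$, $y=A2^{-j\nu}$ and $u=\sqrt K$. Then $b\le\sqrt K/5$, so $ub+b^2/2\le K/4$. Also $y\ge e^{-K/8}$ and, for large $K$, $2^{kd}\le e^{K/4}$. By Markov's inequality, the right side of (\ref{neglect}) is at most
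\[
e^{K/4}e^{-K/2}+4e^{K/4}e^{K/8}e^{-K}\le5e^{-K/4}.
\]
It remains to sum over $j$.
\QED

Problems (\ref{e}) and (\ref{n}) have been studied most closely for Brownian motion. Ritter \cite{Ri} showed that points chosen in advance give an error of order $n^{-1/2}$ at best. For sequential searches, Calvin \cite{Ca07} proved a lower bound of order $\log(1/\eps)\log\log(1/\eps)$ on the number of evaluations, and in \cite{Ca11a} obtained an error $e^{-c\sqrt n}$ in probability. Calvin, Hefter and Herzwurm \cite{CHH} showed that $\mathsf e(n)$ decays faster than any power of $n$. Grill, Valko and Munos \cite{GVM} found a point within $\eps$ of the maximum, with probability $1-\eps$, using $O(\log^2(1/\eps))$ evaluations on average. They left open whether this is optimal.

For integrated Wiener processes see Wasilkowski \cite{Wa}, and Calvin \cite{Ca11b}, who gives a lower bound on the mean number of evaluations. In higher dimensions, Gr\"unew\"alder et al.\ \cite{GAOS} gave polynomial bounds on the mean error, and Bull \cite{Bu} showed that the worst-case rate over a ball of $\mathcal H$ is $n^{-\nu/d}$. For fields with smooth paths, de Freitas, Smola and Zoghi \cite{FSZ} obtained an error of order $\exp\{-\tau n/(\log n)^{d/4}\}$ outside an event of fixed small probability. Their constants depend on the path, so this does not bound the mean error. We know of no earlier matching bounds for (\ref{e}), (\ref{n}) or (\ref{r}) under (A1).

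\section{Solution of the optimal search problem}

The rates will be attained by a threshold rule. A block is abandoned once its estimated distance below the maximum is too large for its size. Branch and bound rules of this kind, analysed by counting nearly optimal blocks, appear in \cite{Mu,FSZ,GVM}. The main new ingredient is the exponential bound on that count in Lemma \ref{count}.

Let $K$ be a large integer, and let $k_0$ be the least integer with $2^{k_0\nu}\ge\beta\sqrt K$, where $\beta$ is a constant. Thus $2^{k_0d}\asymp K^{d/(2\nu)}$. Define the event
\[
G_K=\Big\{\sup_Q|X-I_QX|\le\tfrac142^{-j\nu}\ \text{ for all }0\le j\le K\text{ and }Q\in\Q_{k_0+j}\Big\}.
\]
A given block violates this condition only if $S_Q(X)>\beta\sqrt K/4$. By Lemma \ref{approx} and (\ref{borell}), for large $K$ this has probability at most $e^{-c\beta^2K}$, with $c$ independent of $\beta$. We may therefore fix $\beta$ so that, for all large $K$,
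\begin{equation}\label{good}
2^{(k_0+K)d}\,\P(G_K^c)\le e^{-2K}.
\end{equation}

Choose a {\it schedule} of integers $0=j_0<j_1<\dots<j_r=K$. At stage $0$ every block of $\Q_{k_0}$ is {\it active}. At stage $i$, evaluate $X$ at the nodes of all active blocks and compute
\[
m_i=\max_{Q\ {\rm active}}\ \max_QI_QX .
\]
If $i<r$, a block $Q'\in\Q_{k_0+j_{i+1}}$ is active at stage $i+1$ when it lies in a block $Q$ that is active at stage $i$ and
\[
\max_{Q'}I_QX\ge m_i-\tfrac122^{-j_i\nu}.
\]
After stage $r$, evaluate $X$ at a point $\hat t$ where $m_r$ is attained and return $\hM=X(\hat t)$. We call this the {\it threshold rule}. It never makes more than $C2^{(k_0+K)d}$ evaluations.

\begin{lemma}\label{rule}
On $G_K$ we have $M-\hM\le2^{-K\nu}$, and every block active at stage $i+1$ meets the set $\{X\ge M-2^{-j_i\nu}\}$.
\end{lemma}

\Proof Put $\delta_i=\frac142^{-j_i\nu}$. Suppose that the tagged block $Q=B_{k_0+j_i}$ is active at stage $i$, as it is when $i=0$. Then $|m_i-M|\le\delta_i$ and $I_QX(\vartheta)\ge M-\delta_i\ge m_i-2\delta_i$. So the tagged block is active at stage $i+1$ too. Any block active at stage $i+1$ contains a point where $X\ge m_i-3\delta_i\ge M-4\delta_i$. Finally, $X(\hat t)\ge m_r-\delta_r\ge M-2\delta_r$.
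\QED

The cost of the rule is thus controlled by the numbers
\[
\N(k,y)=\#\{Q\in\Q_k:\max_QX\ge M-y\},\qquad V_L=\sum_{k=0}^L\N(k,2^{-k\nu}).
\]
The tagged fragment alone contributes $L+1$ to $V_L$. We now show that all the other blocks together contribute no more than a constant multiple of this, except with exponentially small probability.

For Brownian motion, the mean number of nearly optimal points is estimated in \cite{GVM}. The principle of comparing near-maxima with the true maximum goes back at least to Molchan \cite{Mo}. Our proof replaces $M$ by a fixed level, which each nearby block then has a fresh chance to exceed. The union bound over subtrees is as in the theory of greedy lattice animals \cite{CGGK}.

\begin{lemma}\label{count}
For all integers $L\ge0$ and $m\ge1$,
\[
\P(V_L\ge m)\le C2^{L\nu}e^{-cm}.
\]
In particular, $(\E V_L^2)^{1/2}\le C(L+1)$ and $\P(V_L>C(L+1))\le e^{-L}$.
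\end{lemma}

\Proof For $z\in\R$ define the subtree
\[
\mathcal T_z=\{Q:\max_QX\ge z-2\cdot2^{-k(Q)\nu}\}.
\]
It is enough to prove that, uniformly in $z$,
\begin{equation}\label{level}
\P(M\le z,\ \#\mathcal T_z\ge m)\le2e^{-cm}.
\end{equation}
Indeed, if $z$ is the least multiple of $2^{-L\nu}$ with $z\ge M$, then $\#\mathcal T_z\ge V_L$. On $\{|M|\le m\}$ this $z$ takes at most $Cm2^{L\nu}$ values, and $\P(|M|>m)\le Ce^{-cm}$ by (\ref{borell}). The lemma then follows from (\ref{level}) after reducing $c$.

Fix $\psi\in C_c^\infty((-\frac12,\frac32)^d)$ with $0\le\psi\le1$ and $\psi=1$ on $\D$. By Lemma \ref{split} we may suppose that $X=F+\kappa\sum_Qg_Q\psi_Q$. Let $u>0$, to be chosen below, and put $q=\P(g_Q>u)$. We construct the coefficients as
\[
g_Q=(1-\xi_Q)g_Q^-+\xi_Qg_Q^+ .
\]
Here $\xi_Q$ is Bernoulli with mean $q$, and $g_Q^-$ and $g_Q^+$ are standard normal variables conditioned to lie in $(-\infty,u]$ and $(u,\infty)$ respectively. All of these variables and $F$ are independent. Put $w_Q=|g_Q|+|g_Q^-|$, so that $0\le g_Q-g_Q^-\le w_Q$. The density of $g_Q^-$ is at most twice the normal density, and hence $\E e^{w_Q}\le C$ with $C$ independent of $u$.

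We first control the $w_Q$ along all subtrees at once. For $Q\in\Q_k$ let
\[
w^*_{Q,j}=\max\{w_{Q'}:Q'\in\Q_{k+j},\ Q'\cap Q\ne\emptyset\},\qquad R_Q=\sum_{j\ge0}2^{-j\nu}w^*_{Q,j}.
\]
The maximum is over at most $3^d2^{jd}$ blocks, so $\E e^{w^*_{Q,j}}\le C2^{jd}$. Let $T$ be a fixed set of $m$ blocks. Divide it into $3^d$ classes, placing $2^{-k}(a+\D)$ according to the residue of $a$ modulo $3$. For fixed $j$, the variables $w^*_{Q,j}$ within one class involve disjoint sets of blocks and are therefore independent. Apply H\"older's inequality over the pairs consisting of an index $j$ and a class, with weights $\lambda2^{-j\nu}$, where $\lambda=3^{-d}(1-2^{-\nu})$. These weights sum to one, and we obtain
\[
\E\exp\Big(\lambda\sum_{Q\in T}R_Q\Big)\le\prod_{j\ge0}(C2^{jd})^{m\lambda2^{-j\nu}}\le C^m .
\]
A subtree with $m$ blocks is determined by listing, in breadth-first order, which children of each block it contains. So there are at most $2^{2^dm}$ of them. By Markov's inequality there is a constant $A_0$, {\it independent of $u$}, such that outside an event of probability $e^{-m}$,
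\begin{equation}\label{animals}
\sum_{Q\in T}R_Q\le A_0m\quad\text{for every subtree $T$ with $m$ blocks.}
\end{equation}
We now fix $u=(2+2^{d+1})A_0+2/\kappa$.

Next we reveal the variables $\xi_Q$ one generation at a time. Put
\[
Y_k=F+\kappa\sum_{k(Q)<k}g_Q\psi_Q+\kappa\sum_{k(Q)\ge k}g_Q^-\psi_Q .
\]
At any point, at most $2^d$ of the functions $\psi_{Q'}$ of a given generation are non-zero. Moreover, if $k(Q')\ge k(Q)$, then $\psi_{Q'}$ vanishes on $Q$ unless $Q'\cap Q\ne\emptyset$. Therefore, on a block $Q\in\Q_k$,
\begin{equation}\label{sandwich}
\kappa2^{-k\nu}(g_Q-g_Q^-)\le X-Y_k\le2^d\kappa2^{-k\nu}R_Q .
\end{equation}
Call $Q\in\Q_k$ {\it critical} if
\[
\max_QY_k+\kappa2^{-k\nu}(u-g_Q^-)\ge z .
\]
If $Q$ is critical and $\xi_Q=1$, then the first inequality in (\ref{sandwich}) gives $M>z$. If $Q\in\mathcal T_z$ and $R_Q\le2A_0$, then $g_Q^-\le2A_0$, and the second inequality in (\ref{sandwich}) together with the choice of $u$ shows that $Q$ is critical.

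Suppose that $M\le z$, that $\#\mathcal T_z\ge m$, and that (\ref{animals}) holds. Then $\mathcal T_z$ contains a subtree with exactly $m$ blocks, and at least half of these have $R_Q\le2A_0$. So there are at least $m/2$ critical blocks, and every critical block has $\xi_Q=0$.

List all blocks as $Q_1,Q_2,\dots$ in order of generation. Whether $Q_i$ is critical is determined by $F$, the variables $g^\pm_Q$, and $\xi_{Q_1},\dots,\xi_{Q_{i-1}}$. Consequently
\[
\prod_{l\le i:\ Q_l\ {\rm critical}}\frac{1-\xi_{Q_l}}{1-q},\qquad i\ge0,
\]
is a non-negative martingale with mean one. On the event just described its supremum is at least $(1-q)^{-m/2}$. By Doob's inequality, the left side of (\ref{level}) is at most $e^{-m}+(1-q)^{m/2}$.
\QED

When $\nu>2$, the set of near-maxima is typically much smaller than Lemma \ref{count} indicates, and the rule can afford to skip generations. The next lemma quantifies this by means of Moreau's proximal map \cite{Mor}.

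\begin{lemma}\label{tilt}
For all $k\ge0$ and $y>0$, we have $\E\,\N(k,y)\le C(1+2^k\sqrt y)^d$.
\end{lemma}

\Proof By Lemma \ref{split}, after conditioning on $F'$ we may suppose that $X(t)=f(t)+\langle a,t\rangle$. Here $f$ is a fixed continuous function and $a=\kappa g$ has a normal density $p$. The function $\Phi(a)=\max_{t\in\D}(f(t)+\langle a,t\rangle)$ is convex and Lipschitz. For $x\in\R^d$, let $\pi(x)$ be the unique minimiser of $v\mapsto\Phi(v)+\frac12|v-x|^2$. The map $\pi$ is continuous.

Let $t'$ lie in a block counted by $\N(k,y)$. There is a point $t\in\D$ with $X(t)\ge\Phi(a)-y$ and $|t-t'|\le\rho:=\sqrt d\,2^{-k}$. Put $v=\pi(a+t')$. Then
\[
\Phi(v)\ge f(t)+\langle v,t\rangle\ge\Phi(a)-y+\langle v-a,t\rangle .
\]
Comparing the minimiser $v$ with the point $a$ gives
\[
\Phi(v)+\tfrac12|v-a|^2-\langle v-a,t'\rangle\le\Phi(a).
\]
Together these imply $\frac12|v-a|^2\le y+\rho|v-a|$, so that $|\pi(a+t')-a|\le r:=2\rho+\sqrt{2y}$. Integrating over $t'$ and $a$, and substituting $x=a+t'$,
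\begin{align*}
2^{-kd}\,\E\,\N(k,y)&\le\int_{\R^d}\int_{\R^d}p(a)\mathbf 1_{\{x-a\in\D\}}\mathbf 1_{\{|\pi(x)-a|\le r\}}\,{\rm d}a\,{\rm d}x\\
&\le Cr^d\int_{\R^d}\sup_{t\in\D}p(x-t)\,{\rm d}x .
\end{align*}
The last integral is finite and does not depend on $f$.
\QED

We can now state the solution of the search problem.

\begin{theorem}\label{main}
Suppose that (A1) holds, with any $d\ge1$ and $\nu>0$. For all large $n$ and small $\eps$,
\begin{itemize}
\item[(i)] $\exp\{-Cn^{2\nu/(2\nu+d)}\}\le\mathsf e(n)\le\exp\{-cn^{2\nu/(2\nu+d)}\}$;
\item[(ii)] $\mathsf n(\eps)\asymp(\log1/\eps)^{1+d/(2\nu)}$ if $\nu<2$, and $\mathsf n(\eps)\asymp(\log1/\eps)^{d/(2\nu)}$ if $\nu>2$;
\item[(iii)] $\mathsf r(n)\asymp(\log n)^{d/(2\nu)}$.
\end{itemize}
Each rate is attained by the threshold rule with a suitable $K$ and schedule.
\end{theorem}

By (i), a fixed budget of order $(\log1/\eps)^{1+d/(2\nu)}$ is necessary and sufficient for mean error $\eps$. So the freedom to stop at a random time saves only a constant factor when $\nu<2$, but a factor $\log(1/\eps)$ when $\nu>2$. Parts (i) and (iii) include $\nu=2$. For part (ii) we do not determine the order at $\nu=2$, where the proof shows only that it lies between the two displayed expressions. We also do not identify the constants.

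\begin{corollary}
For standard Brownian motion $W$ on $[0,1]$,
\[
-\log\mathsf e(n)\asymp\sqrt n,\qquad\mathsf n(\eps)\asymp\log^2(1/\eps),\qquad\mathsf r(n)\asymp\log n .
\]
Any search which finds a point within $\eps$ of the maximum, with probability at least $1-\eps$, makes at least $c\log^2(1/\eps)$ evaluations on average. Thus the bound of \cite{GVM} has the optimal order.
\end{corollary}

\Proof Apply Theorem \ref{main} to $X=W+g$, with $g$ an independent standard normal variable. A search for $W$ gives one for $X$ after an extra evaluation at $0$. A search for $X$ gives one for $W$ by simulating $g$. For the last claim, evaluate the point that is found and return its value. By (\ref{holder}) and Cauchy--Schwarz the mean error is at most $\eps+C\sqrt\eps$, so the lower bound on $\mathsf n$ applies.
\QED

\section{Proof of Theorem \ref{main}}

We must verify that
\begin{itemize}
\item[(a)] the threshold rule attains the three upper bounds, and
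\item[(b)] every search obeys the three lower bounds.
\end{itemize}

We start with (a). Consider first the full schedule $j_i=i$. By Lemma \ref{rule}, on $G_K$ each block active at stage $i+1$ descends from a block counted by $\N(i,2^{-i\nu})$. There are therefore at most $2^{(k_0+1)d}\N(i,2^{-i\nu})$ of them, and
\begin{equation}\label{cost}
N\le CK^{d/(2\nu)}V_K\qquad\text{on }G_K .
\end{equation}
Recall also from (\ref{holder}) that $M-X(t)\le\Gamma$ for every $t\in\D$.

By (\ref{cost}), (\ref{good}) and Lemma \ref{count}, there is a constant $C_1$ such that, outside an event of probability $2e^{-K}$, both $G_K$ occurs and $N\le C_1K^{1+d/(2\nu)}$. Take $K=\lfloor(n/C_1)^{2\nu/(2\nu+d)}\rfloor$. If the rule has not finished after $n$ evaluations, stop it and return $X(t_1)$. By Cauchy--Schwarz the mean error is at most $2^{-K\nu}+Ce^{-K/2}$. This proves the upper bound in (i).

For (ii), run the rule to completion. With any schedule its mean error is at most $2^{-K\nu}+Ce^{-K}$, which is at most $\eps$ for some $K\asymp\log(1/\eps)$. By (\ref{good}), the event $G_K^c$ contributes at most $C$ to $\E N$. With the full schedule, (\ref{cost}) and Lemma \ref{count} give $\E N\le CK^{1+d/(2\nu)}$, for every $\nu$. If $\nu>2$, fix $\theta\in(1,\nu/2)$ and use instead
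\[
j_{i+1}=\min\{K,\max(j_i+1,\lfloor\theta j_i\rfloor)\}.
\]
There are $O(\log K)$ stages, and $j_{i+1}\le\theta j_i+1$. By Lemmas \ref{rule} and \ref{tilt},
\[
\E N\le C2^{k_0d}+C\sum_{i<r}\big(1+2^{k_0+1}2^{-(\nu/2-\theta)j_i}\big)^d\le C\big(2^{k_0d}+\log K\big)\le CK^{d/(2\nu)} .
\]

For (iii), take $K\asymp\log n$ such that $2^{-K\nu}$ and $e^{-K}$ are both at most $1/n$. Use the full schedule, truncated at $n$ evaluations, and spend any remaining evaluations at $\hat t$. The event $G_K^c$ contributes at most $n\E[\Gamma;G_K^c]\le C$ to the regret. On $G_K$, the evaluations at $\hat t$ contribute at most $1$, and stage $0$ contributes at most $C2^{k_0d}\Gamma$. Stage $i+1$ uses at most $C2^{k_0d}V_i$ evaluations. By Lemma \ref{rule} and (\ref{holder}), each of them has $M-X\le(1+\Gamma)2^{-i\gamma}$. Cauchy--Schwarz and Lemma \ref{count} now bound the mean regret by
\[
C2^{k_0d}\Big(1+\sum_{i\ge0}(i+1)2^{-i\gamma}\Big)\le C(\log n)^{d/(2\nu)} .
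\]
This completes (a).

For (b) we need one more property of the tagged fragment. When $\nu<2$, the field falls away from its maximum no faster than $|t-\vartheta|^\nu$ at a positive proportion of scales.

\begin{lemma}\label{spine}
Suppose that $\nu<2$. There is a constant $A\ge2$ such that, for all integers $L\ge12$, the following holds outside an event of probability $e^{-L}$. If $\vartheta\in[\frac14,\frac34]^d$, then at least $L/3$ of the integers $j\in[3,L]$ satisfy
\begin{equation}\label{flat}
M-X(t)\le A2^{-j\nu}\qquad\text{whenever }|t-\vartheta|_\infty\le2^{-j}.
\end{equation}
\end{lemma}

\Proof Fix a block of $\Q_L$ which meets $[\frac14,\frac34]^d$, and let $Q_j$ be its ancestor in generation $j$. For $3\le j\le L$, the concentric cube $3Q_j$ with three times the side lies in $\D$. Consider the seminorm $S=\sum_{j=3}^LS_{3Q_j}$. Lemma \ref{approx} gives $\E S(X)\le CL$ and $S(h)\le C\sqrt L\,\|h\|$. By (\ref{borell}) there is a constant $A_1$ such that $\P(S(X)>A_1L)\le2^{-dL}e^{-L}$.

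Take a union bound over the blocks of $\Q_L$. Outside an event of probability $e^{-L}$, if $\vartheta\in[\frac14,\frac34]^d$ then $\sum_{j=3}^LS_{3B_j}(X)\le A_1L$. In that case at least $L/2-2\ge L/3$ of the terms are at most $2A_1$.

Let $j$ be the index of such a term, and let $|v|_\infty\le2^{-j}$. Both $\vartheta+v$ and $\vartheta-v$ lie in $3B_j$. Since $\nu<2$, the polynomial $I_{3B_j}X$ is affine and its second differences vanish. As $X(\vartheta-v)\le X(\vartheta)$, we obtain
\[
M-X(\vartheta+v)\le2X(\vartheta)-X(\vartheta+v)-X(\vartheta-v)\le8A_1(3\cdot2^{-j})^\nu .
\]
Take $A=\max(2,8\cdot3^\nu A_1)$.
\QED

We turn to the lower bound in (i). Consider a search with $N\le n$, and put $K=n^{2\nu/(2\nu+d)}$. Let $j$ and $k$ be the least integers with $2^{jd}\ge K$ and $2^{kd}>n$. By Lemma \ref{approx}(iii) there is $y\asymp2^{-j\nu}$ such that $\sup|X|\le y/2$ with probability at least $e^{-C_2K}$, for a constant $C_2$. At least one block of $\Q_k$ is unexplored, and on this event it is $y$-neglected. In (\ref{neglect}) we have
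\[
b\le C(n/K)^{\nu/d}=C\sqrt K .
\]
Choose $u$ to be a large multiple of $\sqrt K$, so that $2^{kd}e^{-u^2/2}\le\frac12e^{-C_2K}$. Then (\ref{neglect}) gives $\P(|M-\hM|\ge y/2)\ge e^{-CK}$. Since $y\ge cK^{-\nu/d}$, it follows that $\E|M-\hM|\ge e^{-CK}$.

For the remaining bounds, fix $\phi\in C_c^\infty((\frac14,\frac34)^d)$ with $\phi\ge0$ and $\max\phi=1$. The event $G=\{\sup|X-\phi|\le\frac14\}$ has positive probability. On $G$,
\begin{equation}\label{shape}
M-X\le\tfrac32\ \text{ on }\D,\qquad M-X\ge\tfrac12\ \text{ outside }(\tfrac14,\tfrac34)^d .
\end{equation}

Consider a search with mean error at most $\eps=e^{-K}$, where $K$ is large. Apply Lemma \ref{line}, taking $A$ from Lemma \ref{spine} if $\nu<2$ and $A=2$ otherwise. Note that $2^{\ell d}\asymp K^{d/(2\nu)}$. With probability at least $\P(G)/2$, both $G$ and (\ref{star}) hold. The case $j=0$ of (\ref{star}), together with (\ref{shape}), then shows that every block of $\Q_\ell$ is explored. Hence $\E N\ge cK^{d/(2\nu)}$ for every $\nu$. This is the lower bound in (ii) when $\nu>2$.

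When $\nu<2$, put $L=\lfloor\eta K\rfloor$. With probability at least $\P(G)/3$, the conclusion of Lemma \ref{spine} holds as well as $G$ and (\ref{star}). On this event $\vartheta\in[\frac14,\frac34]^d$, by (\ref{shape}). For each $j$ satisfying (\ref{flat}), the shell
\[
\{t:2^{-j-1}<|t-\vartheta|_\infty\le2^{-j}\}
\]
contains at least $(2^{\ell-1}-2)^d$ blocks of $\Q_{\ell+j}$. By (\ref{flat}) and (\ref{star}), all of them are explored. The shells are disjoint, so $N\ge(L/3)(2^{\ell-1}-2)^d$ on this event. Thus $\E N\ge cK^{1+d/(2\nu)}$, which completes (ii).

Finally, consider a search with $N=n$. If its mean cumulative regret exceeds $\sqrt n$, the lower bound in (iii) holds for it when $n$ is large. Otherwise the estimate $\hM=\max_{i\le n}X(t_i)$ has mean error at most $n^{-1/2}$, and the argument above applies with $K=\frac12\log n$. With probability at least $\P(G)/2$, the event $G$ occurs and every block of $\Q_\ell$ is explored. At least half of these blocks lie outside $(\frac14,\frac34)^d$, and by (\ref{shape}) each of those contributes at least $\frac12$ to the regret. The mean cumulative regret is therefore at least $c2^{\ell d}\ge c(\log n)^{d/(2\nu)}$.
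\QED

\end{document}
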